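\documentclass[prd,aps]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{A Sharp Threshold for Anderson Localization in an Arbitrary Background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Noise localizes the Bloch waves of a one-dimensional periodic potential.
We show that for white noise of strength $\sigma$ the background need not be
periodic, bounded or continuous. For every locally integrable background with
$V(x)\geq -F|x|-C$ and $F<\sigma^2/2$, the spectrum is almost surely pure point.
The constant $1/2$ is optimal. If the negative part of $V$ has bounded averages,
the eigenfunctions decay exponentially at a rate of at least
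$\sigma^2/(8k^2+C_0\sigma^{4/3})$, where $k/\pi$ is the density of nodes of the
noiseless solutions and $C_0$ is an absolute constant. The constant $8$ is also
optimal. We further determine exactly which part of the absolutely continuous
spectrum of a background survives the noise. The proofs rest on a lower bound for
the growth of a noisy parametric oscillator which holds for every driving term.
\end{abstract}

\maketitle

\section{Introduction}

An electron travels freely through a perfect one-dimensional crystal, but an
arbitrarily weak random potential traps it \cite{Anderson,Mott}. The first
rigorous proof of this localization, for a constant background, is in
\cite{GMP}. Brandenberger and Craig \cite{BC} outlined a proof for a periodic
background. They read the Schr\"odinger equation as the equation of a
parametrically driven oscillator, as it occurs in the theory of reheating after
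inflation, and used the fact that noise makes the Lyapunov exponent of this
oscillator positive in the stability bands \cite{ZMCB}. The argument needs
periodicity, and gives no estimate of the localization length.

One may ask how much has to be assumed about the background. On the lattice any
bounded background is allowed, even for singular disorder \cite{GK}. In the
continuum, deterministic backgrounds were treated by spectral averaging in
\cite{KS}, periodic ones with Bernoulli disorder in \cite{DSS}, and bounded ones
with relatively compact local translates in \cite{DS}. For white noise without a
background see \cite{DL}.

Some restriction is needed, since a background which accelerates the particle
weakens the scattering. In a constant electric field, $V(x)=-Fx$, localization is
lost as $F$ grows \cite{DeSiSo}. For white noise of strength $\sigma$, Minami
\cite{Minami} showed that the spectrum is pure point if $F<\sigma^2/2$ and
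singular continuous if $F>\sigma^2/2$. Frank and Larson \cite{FL} found the same
threshold for a lattice of random point scatterers. These two works are the
closest to ours. Both use the asymptotics of the Airy functions, which are lost
once a general potential is added to the field. Even adding a non-negative
potential is not obviously harmless, since raising a potential can increase the
transmission through it.

In this paper we prove that, for white noise, the constant field is nevertheless
the worst case: \emph{every} locally integrable background with
$V(x)\geq -F|x|-C$ and $F<\sigma^2/2$ gives pure point spectrum. The reason is a
bound on the growth of solutions in which the background enters only through the
number of nodes of its own solutions. For a periodic or ergodic background with
rotation number $k(E)$, it says that the Lyapunov exponent obeys
\begin{equation}\label{mu}
\mu(E)\;\geq\;\frac{\sigma^2}{8k(E)^2+C_0\,\sigma^{4/3}}
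\end{equation}
at every energy and every noise strength, with an absolute constant $C_0$. The
weak-noise exponent $\sigma^2/8k^2$ of a free particle \cite{LGP} is thus, to
leading order, a lower bound for all backgrounds. To our knowledge neither
statement was known.

We first prove the growth bound in the language of the oscillator. We then
translate it to the Schr\"odinger equation, where it also yields results above
the threshold, for decaying noise, and on the absolutely continuous spectrum.

\section{Results on the Effects of Noise on Parametric Resonance}

We consider the oscillator
\begin{equation}\label{osc}
\ddot\chi+\left[E-V(t)-\sigma(t)\dot B(t)\right]\chi=0 .
\end{equation}
In the reheating problem $E$ is the squared frequency of a Fourier mode and $-V$
is the driving term. We assume only the following:
\begin{itemize}
\item $V$ is real and locally integrable.
\item $\sigma$ is positive, continuous and bounded. We write $D=\sigma^2/2$.
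\item $B$ is a standard two-sided Brownian motion.
\end{itemize}
Both $V$ and $\sigma$ are deterministic. Any further noise which is independent
of $B$ can be included in $V$ by conditioning.

The transfer matrix, acting on $(\chi,\dot\chi)$, solves
\[
dT=(A\,dt+\sigma N\,dB)\,T,\quad T(0)=1,\qquad
A=\begin{pmatrix}0&1\\V-E&0\end{pmatrix},\quad
N=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
Since $N^2=0$, the It\^o and Stratonovich interpretations agree, and $\det T=1$.
We write $T_0$ for the transfer matrix without noise.

For a bounded interval $J$, let $n_E(J)$ be one plus the number of interior zeros
of a non-zero noiseless solution vanishing at the left end of $J$. By Sturm's
theorem, $n_E(J)-1$ is the number of Dirichlet eigenvalues of $-d^2/dt^2+V$ on
$J$ below $E$. Put $\lambda(J)=\int_J\sigma^{2/3}$ and
\begin{equation}\label{Gamma}
\Gamma_E(t)=\sup\sum_j\frac{\lambda(J_j)^3}{8\pi^2n_E(J_j)^2+C_0\lambda(J_j)^2},
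\end{equation}
where the supremum is over finite partitions of the interval between $0$ and $t$
into intervals $J_j$. This function is non-decreasing in $|t|$ and non-increasing
in $E$. Throughout, ${\bf e}$ is a uniformly distributed unit vector, independent
of $B$.

\stmt{Theorem 1.} {\it There is an absolute constant $C_0$ such that, for all
$V,\sigma,E$, all $t>0$, $0<s<2$ and $G\in SL_2(\RR)$,}
\begin{equation}\label{growth}
\EE\,|G\,T(t){\bf e}|^{-s}\leq\exp\left[-s(1-s/2)\,\Gamma_E(t)\right].
\end{equation}

Jensen's inequality and the limit $s\to0$ give $\EE\log\|T(t)\|\geq\Gamma_E(t)$.
Suppose that $\sigma$ is constant and that $V$ is periodic, or stationary and
ergodic with $\EE|V(0)|<\infty$ and independent of $B$. Then
$\mu(E)=\lim t^{-1}\EE\log\|T(t)\|$ and $k(E)=\lim\pi n_E([0,t])/t$, and the
partition with a single interval gives (\ref{mu}). For $V=0$ one has
$\mu\sim\sigma^2/8E$ as $E\to\infty$ \cite{LGP}, so the constant $8$ cannot be
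lowered. At $E=0$ scaling gives $\mu={\rm const}\cdot\sigma^{2/3}$, so the second
term in the denominator has the right form.

To prove Theorem 1 we follow the distribution of the direction of the solution.
Proving growth by contracting a norm of this distribution is an idea of
Furstenberg \cite{Fur}; see also \cite{SVW}. The contraction rate will be a
Fisher information, whose relation to Lyapunov exponents is known from
\cite{Bax,BBPS}. The new step is a sharp lower bound for the contraction between
two nodes of the background. In this proof $C$ denotes absolute constants.

\step{The distribution of directions.}
All functions on $\RR^2\setminus\{0\}$ below are smooth, even and homogeneous.
For $h$ of degree $-2$ put
\[
\oint h=\frac1\pi\int_0^\pi h(\cos\vartheta,\sin\vartheta)\,d\vartheta
=\frac1\pi\int_\RR h(1,y)\,dy .
\]
This integral is invariant under $h\mapsto h\circ G$ for $G\in SL_2(\RR)$. Hence
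$\oint L_Xh=0$ for traceless $X$, where $L_Xh(w)=Xw\cdot\nabla h(w)$. For a
vector $v$ let $N_vw=\det(w,v)\,v$ and $L_v=L_{N_v}$. Then $GNG^{-1}=N_{Ge_2}$,
where $e_1,e_2$ is the standard basis.

A \emph{frame} is a deterministic, locally absolutely continuous path $G(t)$ in
$SL_2(\RR)$. Given a frame and $0\leq s<2$, put
\[
M=GT,\qquad v=Ge_2,\qquad \tilde A=\dot GG^{-1}+GAG^{-1},\qquad
f_t(w)=\EE\,|M(t)^{-1}w|^{s-2}.
\]
On bounded intervals $\sup\|M\|$ has all moments, so $f_t$ is smooth and positive
and we may differentiate under the expectation. Since
$d(M^{-1})=-M^{-1}(\tilde A\,dt+\sigma N_v\,dB)$, It\^o's formula gives
\begin{equation}\label{FP}
\partial_tf=-L_{\tilde A}f+D\,L_v^2f .
\end{equation}
The invariance of $\oint$ shows that, for $\phi$ of degree $-s$,
\begin{equation}\label{dual}
\EE\,\phi(M(t){\bf e})=\oint\phi f_t .
\end{equation}

A \emph{density} is a positive function $p$ of degree $-2$ with $\oint p=1$. We
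use the doubled angles $\theta=2\arg w$ and $\alpha=2\arg v$, and define the
moments and the Fisher information of $p$ by
\[
c_l=\oint e^{il\theta}p,\qquad I(p,v)=\oint\frac{(L_vp)^2}{p}.
\]
On functions of degree zero,
\begin{equation}\label{Lv}
L_v\phi=|v|^2\left(1-\cos(\theta-\alpha)\right)\phi'(\theta).
\end{equation}

Every density can be brought to $c_1=0$ by an element of $SL_2(\RR)$, as in
Hersch's normalization \cite{Hersch}. Indeed, the function
$G\mapsto\oint p\log(|Gw|/|w|)$ is at least $\log\|G\|$ minus a constant, because
$p$ is bounded on the unit circle. It therefore has a minimizer $G$. Varying $G$
to $e^XG$ with $X$ symmetric and traceless shows that $p\circ G^{-1}$ has
$c_1=0$.

The uniform density has $2I=|v|^4$. Other densities can have a smaller $I$ in
some directions $\alpha$. The next lemma shows that they cannot do so in a
suitable mean over $\alpha$. A mean of this kind also appears in Zhang's affine
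Sobolev inequality \cite{Zhang}.

\stmt{Lemma 1.} {\it For each complex $\zeta$ with $|\zeta|\leq1$ there is a
positive continuous $2\pi$-periodic function $h_\zeta$ with
\begin{equation}\label{mean}
\frac1{2\pi}\int_0^{2\pi}h_\zeta(\alpha)^{-1/2}d\alpha\leq1
\end{equation}
such that every density with $|c_1|\leq1/2$ satisfies, for all $v\neq0$,}
\begin{align}
I(p,v)&\geq|v|^4/(4\pi^2),\label{crude}\\
2I(p,v)&\geq|v|^4\left[h_\zeta(\alpha)-C\left(|c_1|+|c_2-\zeta|\right)\right].
\label{sharp}
\end{align}

\step{Proof.} By homogeneity we take $|v|=1$. For (\ref{crude}), rotate $v$ to
$e_2$. Then $P(y)=p(1,y)/\pi$ is a probability density on $\RR$ and
$I=\int P'^2/P$, so that $\sup P\leq\frac12\int|P'|\leq\frac12\sqrt I$. Therefore
\[
\frac14\leq\oint\frac{1-\cos(\theta-\alpha)}2\,p=\int\frac{P\,dy}{1+y^2}
\leq\frac\pi2\sqrt I .
\]

For (\ref{sharp}), expand $\oint(L_vp/p+\phi)^2p\geq0$ and integrate by parts.
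This gives the Cram\'er--Rao bound $I\geq\oint(2L_v\phi-\phi^2)p$. Take
$\phi=\xi_1\sin(\theta-\alpha)+\xi_2\cos(\theta-\alpha)$. By (\ref{Lv}),
\begin{equation}\label{CR}
2I\geq\Pi(\xi;c_2e^{-2i\alpha})-4|\xi||c_1|,
\end{equation}
where, for $z=z_1+iz_2$,
\[
\Pi(\xi;z)=-2(1+z_1)\xi_1+2z_2\xi_2-(1-z_1)\xi_1^2-(1+z_1)\xi_2^2-2z_2\xi_1\xi_2 .
\]
Define
\[
h_\zeta(\alpha)=\max\Big\{\frac1{2\pi^2},\ \max_{|\xi|\leq R}\Pi(\xi;\zeta e^{-2i\alpha})\Big\}.
\]
Then (\ref{sharp}) follows from (\ref{crude}) and (\ref{CR}), with $C$ depending
only on $R$. It remains to find one $R$ for which (\ref{mean}) holds for all
$\zeta$. The left side of (\ref{mean}) is a continuous function $m_R(\rho)$ of
$\rho=|\zeta|$, non-increasing in $R$.

Let $z=\rho e^{2i\gamma}$ with $\rho<1$. The quadratic part of $\Pi$ is negative
definite with determinant $1-\rho^2$, and
\[
\max_{\xi\in\RR^2}\Pi=\frac{(1+z_1)^3+z_2^2(3+z_1)}{1-\rho^2}
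=X_+^2\cos^2\gamma+X_-^2\sin^2\gamma,\qquad
X_\pm=\frac{(1\pm\rho)^{3/2}}{(1-\rho^2)^{1/2}} .
\]
By Gauss's formula, the mean over $\gamma$ of the inverse square root of this
expression is the reciprocal of the arithmetic-geometric mean of $X_+$ and $X_-$.
The arithmetic mean of $X_\pm$ is at least $(1-\rho^2)^{-1/2}$, by convexity, and
their geometric mean is $(1-\rho^2)^{1/4}$. The arithmetic-geometric mean is at
least the geometric mean of these two numbers, which is
$(1-\rho^2)^{-1/8}\geq1$. So $m_R(\rho)\leq1$ whenever the disc $|\xi|\leq R$
contains the maximizers for all $\gamma$.

For $\rho=1$ the quadratic part has a kernel. The numerator above, now equal to
$8\cos^2\gamma$, vanishes exactly when the linear part vanishes on that kernel.
Hence $\sup_\xi\Pi=\infty$ for almost every $\gamma$, and $m_R(1)\to0$ as
$R\to\infty$ by dominated convergence. Choose $R_1$ with $m_{R_1}(1)<1$, then
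$\rho_0<1$ with $m_{R_1}<1$ on $[\rho_0,1]$. Finally choose $R\geq R_1$ so large
that the disc contains all maximizers for $\rho\leq\rho_0$. \done

\step{Proof of Theorem 1.} Let $r=2/(2-s)$, so that $f^r$ has degree $-2$. Put
\[
Z(t)=\oint f_t^r,\qquad p_t=f_t^r/Z(t),\qquad
\Lambda(t)=\frac12\int_0^tD\,I(p,v)\,dt' .
\]
Neither $Z$ nor $\Lambda$ depends on the frame. We compute in a frame
$G(t)=G_0T_0(t)^{-1}$, for which $\tilde A=0$. For $\phi$ of degree zero,
(\ref{FP}), an integration by parts and $(r-1)/r=s/2$ give
\begin{equation}\label{mom}
\frac d{dt}\oint\phi f^r=-DZ\left[\oint L_v\phi\,L_vp
+\frac s2\oint\phi\,\frac{(L_vp)^2}p\right].
\end{equation}
With $\phi=1$ we find $Z=e^{-s\Lambda}$. By (\ref{dual}) and H\"older's
inequality, in any frame
\[
\EE|M(t){\bf e}|^{-s}\leq Z(t)^{1/r}=e^{-s(1-s/2)\Lambda(t)} .
\]
We must therefore show that $\Lambda\geq\Gamma_E$.

Let $J=[t_0,t_1]$ have $n_E(J)=1$, and let $\delta$ be the increment of $\Lambda$
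on $J$. Suppose first that $\delta\leq1/200$. Choose $G_0$ so that $c_1=0$ at
time $t_0$, and let $\zeta$ be the value of $c_2$ at that time. As long as
$|c_1|\leq1/2$, (\ref{crude}) gives $|v|^2\leq2\pi\sqrt I$. Then (\ref{Lv}) and
(\ref{mom}) yield
\[
|\dot c_l|\leq D\left(2l|v|^2\sqrt I+sI\right)\leq(8\pi l+4)\dot\Lambda .
\]
By continuity, $|c_1|+|c_2-\zeta|\leq84\,\delta<1/2$ on all of $J$. Lemma 1 now
gives $|v|^4h_\zeta(\alpha)\leq2(1+C\delta)I$ on $J$, and hence
\begin{equation}\label{frozen}
\int_J\sigma^2|v|^4h_\zeta(\alpha)\,dt\leq8\delta(1+C\delta).
\end{equation}

In this frame $\dot v=-Ge_1$, so $\det(v,\dot v)=1$, that is,
$dt=\frac12|v|^2d\alpha$. The function $\det(v(t_0),v(t))$ is a noiseless
solution vanishing at $t_0$. It has no zero inside $J$, so $\alpha$ increases by
at most $2\pi$ on $J$. By H\"older's inequality, (\ref{frozen}) and (\ref{mean}),
\[
\lambda(J)^3\leq\int_J\sigma^2|v|^4h_\zeta\,dt\;
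\Big(\int_J|v|^{-2}h_\zeta^{-1/2}dt\Big)^2\leq8\pi^2\delta(1+C\delta).
\]
Thus $\lambda(J)\leq(8\pi^2\delta)^{1/3}+C\delta$. If instead $\delta>1/200$, we
cut $J$ into at most $400\,\delta$ pieces with increments at most $1/200$. This
gives $\lambda(J)\leq C\delta$, so the same inequality holds.

A general interval $J$ is cut by the zeros of the noiseless solution into
$n=n_E(J)$ intervals of the kind just treated. Summing, and using the concavity
of the cube root, we get $\lambda\leq(8\pi^2n^2\delta)^{1/3}+C\delta$ for
$\lambda=\lambda(J)$ and the increment $\delta$ on $J$. Therefore
\[
8\pi^2n^2\delta\geq(\lambda-C\delta)_+^3\geq\lambda^3-3C\lambda^2\delta ,
\]
which says that $\delta\geq\lambda^3/(8\pi^2n^2+C_0\lambda^2)$ with $C_0=3C$.
Summing over a partition gives $\Lambda\geq\Gamma_E$. \done

For localization we need a decaying solution as well as a growing one. No
multiplicative ergodic theorem is available here, and we have no bound on the
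transfer matrices over unit intervals. The next theorem takes the place of both.
We write $\|\cdot\|_L$ for the norm of $L^2(0,L)$.

\stmt{Theorem 2.} {\it Fix $E$, and suppose that some noiseless solution
$\varphi$ has $\int_0^\infty\sigma^2\varphi^4=\infty$. This is the case whenever
$\Gamma_E(t)\to\infty$. Then almost surely (\ref{osc}) has a real solution
$\psi\neq0$ such that, for every $\eta\in(0,1)$ and some random constant
$C_\eta$,
\begin{equation}\label{tail}
\int_t^\infty\sigma^2\psi^4\leq C_\eta\,e^{-4(1-\eta)\Gamma_E(t)},\qquad t\geq0 .
\end{equation}
Unless all solutions are square integrable, every solution $u$ linearly
independent of $\psi$ satisfies}
\begin{equation}\label{sub}
\liminf_{L\to\infty}\|\psi\|_L/\|u\|_L=0 .
\end{equation}

\step{Proof.} Suppose first that $\int_0^\infty\sigma^2\varphi^4<\infty$ for all
noiseless solutions. The matrix $S=T_0^{-1}T$ satisfies
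\begin{equation}\label{mart}
dS=\sigma N_vS\,dB,\qquad\|N_v\|=|v|^2=\varphi_1^2+\varphi_2^2 ,
\end{equation}
where $(\varphi_1,\varphi_2)$ is the first row of $T_0$. By Gronwall's inequality
$S$ is an $L^2$-bounded martingale, so it converges almost surely to some
$S_\infty\in SL_2(\RR)$. Theorem 1 with $G=T_0(t)^{-1}$ and Fatou's lemma then
show that $\Gamma_E$ is bounded. This proves the second sentence of the theorem.

\step{A frame adapted to the noise.} Let $a,b$ solve
\[
\dot a=V-E-a^2+b^2,\qquad\dot b=-2ab+\frac D{4b},\qquad a(0)=0,\quad b(0)=1 .
\]
This is the noiseless Riccati equation for $a+ib$ with a damping term of the kind
used in the self-consistent Born approximation. The quantity $Y=(1+a^2+b^2)/b$
obeys $\dot Y\leq(|V-E+1|+D/4)Y$. So the solution exists for all $t\geq0$, with
$b>0$. Define
\[
G=\begin{pmatrix}b^{1/2}&0\\-ab^{-1/2}&b^{-1/2}\end{pmatrix},\qquad
\tau(t)=\int_0^t\frac D{b^2} .
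\]
A direct computation gives
\begin{equation}\label{Atilde}
\tilde A=b\begin{pmatrix}0&1\\-1&0\end{pmatrix}
+\frac{\dot\tau}8\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad N_v=N/b .
\end{equation}
The first component of $G(\chi,\dot\chi)$ is $b^{1/2}\chi$, and
$\sigma^2\chi^4dt=2(b\chi^2)^2d\tau$. By (\ref{Atilde}),
$\|GT_0\|\leq e^{\tau/8}$. If $\tau$ were bounded, all noiseless solutions would
therefore have $\int\sigma^2\varphi^4<\infty$. So our hypothesis implies
$\tau(t)\to\infty$.

We claim that in this frame, for every fixed $w\neq0$ and $\varepsilon>0$,
\begin{equation}\label{apriori}
\EE|M(t){\bf e}|^{-3/4}\leq e^{-\tau(t)/128},\qquad
\PP\left(|\sin\angle(M(t){\bf e},w)|\leq\varepsilon\right)\leq C\sqrt\varepsilon .
\end{equation}
Put $\Phi(y)=f_t(1,y)$, $\kappa=1-s$ and $g=(1+y^2)^{\kappa/2}\Phi$. Then
$g=O(|y|^{-1})$ and $g'=O(y^{-2})$, and the norm of $g$ in $L^2(\RR)$ is given by
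$\|g\|^2=\int_0^\pi f_t(\cos\vartheta,\sin\vartheta)^2d\vartheta$. The rotation
in (\ref{Atilde}) does not change this norm. The other terms of (\ref{FP})
contribute $\dot\tau\,[\Phi''+\frac14y\Phi'+\frac{2-s}8\Phi]$ to
$\partial_t\Phi$. Integrating by parts,
\begin{equation}\label{energy}
\frac12\frac{d\|g\|^2}{d\tau}=-\|g'\|^2-\frac\kappa8\|g\|^2
+\int\left[\frac{\kappa^2y^2}{(1+y^2)^2}+\frac\kappa{4(1+y^2)}\right]g^2dy .
\end{equation}
We use the inequality $\sup g^2\leq\|g\|\|g'\|$.

For $s=3/4$ the bracket has integral $3\pi/32$. The right side of (\ref{energy})
is then at most $(9\pi^2/4096-1/32)\|g\|^2\leq-\|g\|^2/128$. Thus
$\|g\|\leq\sqrt\pi\,e^{-\tau/128}$, and the first bound in (\ref{apriori})
follows from (\ref{dual}) and the Cauchy--Schwarz inequality.

For $s=0$ we have $\int g/(1+y^2)\leq\int\Phi=\pi$. The last term of
(\ref{energy}) is then at most $\frac{5\pi}4(\|g\|\|g'\|)^{1/2}$, and the right
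side is at most $C-\|g\|^2/16$. So $\|g\|$ stays bounded. By (\ref{dual}), the
direction of $M(t){\bf e}$ has a density bounded in $L^2$, which gives the second
bound.

\step{The decaying solution.} Define $t_j$ by $\tau(t_j)=j$, and put
\[
M_j=M(t_j),\qquad R_j=|M_j{\bf e}|,\qquad
K_j=\sup_{t_j\leq t\leq t_{j+1}}\|M(t)M_j^{-1}\| .
\]
After the deterministic rotation in (\ref{Atilde}) is removed, $M$ solves a
linear equation whose coefficients are bounded in the time $\tau$. The
inequalities of Doob and Gronwall give $\EE K_j^2\leq C$. Now apply Markov's
inequality and the Borel--Cantelli lemma to this bound, to (\ref{apriori}), and
to (\ref{growth}) with $s=\eta$ and $G=G(t_j)$. Almost surely, for each rational
$\eta\in(0,1)$ and all large $j$,
\begin{equation}\label{BC}
K_j\leq j,\qquad R_j\geq e^{j/200},\qquad
R_j\geq j^{-2/\eta}e^{(1-\eta/2)\Gamma_E(t_j)} .
\end{equation}

We find the decaying direction as in Ruelle's argument \cite{Ruelle}. Let $w_j$
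be a unit vector with $|M_jw_j|=\|M_j\|^{-1}$. Then
\[
|\det(w_j,w_{j+1})|\leq|M_{j+1}w_j|\,|M_{j+1}w_{j+1}|
\leq K_j\|M_j\|^{-1}\|M_{j+1}\|^{-1},
\]
which is summable. So, up to sign, $w_j$ converges to a unit vector $w_\infty$,
and $|M_lw|/\|M_l\|\to|\det(w,w_\infty)|$ for every $w$. It follows that
$M_jw_\infty$ spans the unique line on which
$M_lM_j^{-1}/\|M_lM_j^{-1}\|$ tends to zero as $l\to\infty$. This line depends
only on the noise after $t_j$, and is therefore independent of $M_j{\bf e}$. By
(\ref{apriori}), almost surely
$|\sin\angle(M_j{\bf e},M_jw_\infty)|\geq j^{-4}$ for large $j$. Since
$|\det(M_j{\bf e},M_jw_\infty)|\leq1$, we obtain $|M_jw_\infty|\leq j^4/R_j$.

Let $\psi$ have initial data $w_\infty$. On $[t_{j-1},t_j]$, for large $j$, we
have $b^{1/2}|\psi|\leq K_{j-1}^2|M_jw_\infty|\leq j^6/R_j$. Hence
\[
\int_{t_{j-1}}^{t_j}\sigma^2\psi^4\leq2j^{24}R_j^{-4}
\leq2j^{24+8/\eta}\,e^{-\eta j/100}\,e^{-4(1-\eta)\Gamma_E(t_j)},
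\]
where we used the last two bounds in (\ref{BC}) with weights $\eta/2$ and
$1-\eta/2$. Summing over the $j$ with $t_j\geq t$ proves (\ref{tail}).

For (\ref{sub}), let $\nu$ be the measure $dt/b$, and note that $b\psi^2\to0$. If
$\nu$ is finite, then $\psi\in L^2$ and (\ref{sub}) is clear. Otherwise
$\|\psi\|_L^2=o(\nu[0,L])$. Let $u$ have initial data ${\bf e}$. The two bounds
(\ref{apriori}) imply $\PP(b(t)u(t)^2\leq1)\to0$. So the $\nu$-fraction of
$[0,L]$ on which $bu^2\leq1$ tends to zero in mean, and almost surely along a
subsequence. Thus $\limsup\|u\|_L^2/\nu[0,L]\geq1$. This proves (\ref{sub}) for
this $u$, and by linearity for all others. \done

\section{Application to Anderson Localization}

We now read the time $t$ as a position $x$. In units with $\hbar=2m=1$,
Eq.~(\ref{osc}) becomes $H\psi=E\psi$, where
\[
H=H_0+\sigma(x)B'(x),\qquad H_0=-\frac{d^2}{dx^2}+V(x) .
\]
For each realization we set $Q(x)=\int_0^x(V\,dy+\sigma\,dB)$ and define
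$H\psi=-(\psi'-Q\psi)'-Q\psi'$ on its maximal domain in $L^2(\RR)$. The solutions
are $C^1$, are jointly measurable in the energy and the realization, and agree
with those of the previous section. Weyl and Sturm theory hold for such operators
in their usual form \cite{EGNT}.

We assume that $H_0$ and, almost surely, $H$ are in the limit point case at both
ends, so that no boundary condition at infinity is needed. We show below that
this is automatic if $\int_{-L}^LV_-=O(L^3)$, where $V_-=\max(-V,0)$. In
particular it is automatic in our main result, which is the following.

\stmt{Theorem 3.} {\it Let $V$ be real and locally integrable. Each of the
following holds almost surely.

(a) Let $\sigma$ be constant and $V(x)\geq-F|x|-C$ with $F>0$. If
$F<\sigma^2/2$, the spectrum of $H$ is pure point. If $F\geq\sigma^2/2$, the
spectral measure is carried by a set of Hausdorff dimension at most
$1-\sigma^2/2F$.

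(b) Let $\sigma$ be constant and $\int_{-L}^LV_-=O(L)$. Then
$k(E)=\limsup_{|x|\to\infty}\pi n_E(J_x)/|x|$ is finite, where $J_x$ is the
interval between $0$ and $x$. The spectrum is pure point, and every eigenfunction,
with eigenvalue $E$, satisfies
\[
\limsup_{|x|\to\infty}\frac1{|x|}\log\|\psi\|_{L^2(x,x+1)}
\leq-\frac{\sigma^2}{8k(E)^2+C_0\sigma^{4/3}} .
\]

(c) Let $V\geq0$ and $\sigma(x)=\sigma_0(1+|x|)^{-\beta}$. If $0<\beta<1/2$, the
spectrum is pure point. If $\beta=1/2$, it is pure point below $\sigma_0^2/4$.}
\medskip

Minami's example $V=-Fx$ \cite{Minami} shows that the threshold in (a) cannot be
raised. In the model of \cite{FL}, the spectral measure vanishes on sets of
dimension less than the same number $1-\sigma^2/2F$. Part (c) is a counterpart,
for all non-negative backgrounds, of the results on decaying noise in
\cite{KU,KLS}. We shall deduce Theorem 3 from a general criterion.

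\stmt{Theorem 4.} {\it Suppose that $\Gamma_{E_0}(x)\to\infty$ as
$x\to\pm\infty$. Then almost surely the spectrum of $H$ below $E_0$ is purely
singular, and for spectrally almost every $E<E_0$ there is a solution $\psi\neq0$
which obeys (\ref{tail}) at $+\infty$ and its mirror image at $-\infty$. If
moreover
\begin{equation}\label{crit}
\liminf_{|x|\to\infty}\frac{\Gamma_{E_0}(x)}{\log\left|\int_0^x\sigma^{-2}\right|}>\frac14 ,
\end{equation}
then the spectrum below $E_0$ is pure point, and these solutions are the
eigenfunctions.}
\medskip

We need two standard tools, whose short proofs we include.

\step{Counting zeros} (compare \cite{Hartman}). Lyapunov's inequality states that
$|J|\int_J(E-V)_+\geq4$ if $J$ joins two zeros of a noiseless solution. With the
Cauchy--Schwarz inequality it gives, for any $J$,
\begin{equation}\label{Lyap}
4\,(n_E(J)-1)^2\leq|J|\int_J(E-V)_+ .
\end{equation}
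Let $n^H(L)$ be the analogue of $n_E([0,L])$ for $H$. Write
$\int_0^x\sigma\,dB=Q_1+Q_2$, where $Q_1$ is the linear interpolation at the
integers. Almost surely $Q_1'$ and $Q_2$ are $O(\sqrt{\log L})$ on $[0,L]$. With
Dirichlet conditions on $[0,L]$, the noise contributes
$\int Q_1'\psi^2-2\int Q_2\psi\psi'$ to the quadratic form, and this is at least
$-\frac12\int\psi'^2-C\log L\int\psi^2$. The min-max principle and (\ref{Lyap})
give
\begin{equation}\label{nH}
n^H(L)^2\leq CL\int_0^L(V_-+\log L)\,dx,\qquad L\geq2 .
\end{equation}
From here on, constants may depend on $E$ and on the realization.

Let $\psi,u$ be real solutions with orthonormal initial data. For $q>0$ the
vector $(q\psi,u/q)$ turns with angular speed $(q^2\psi^2+u^2/q^2)^{-1}$, through
a total angle of at most $\pi n^H(L)$ on $[0,L]$. The Cauchy--Schwarz inequality
and optimization over $q$ give
\begin{equation}\label{prod}
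|J|^2\leq2\pi\,n^H(L)\,\|\psi\|_{L^2(J)}\|u\|_{L^2(J)},\qquad J\subset[0,L].
\end{equation}
If $\int_{-L}^LV_-=O(L^3)$, then $n^H(L)=O(L^2)$, and (\ref{prod}) with
$J=[L/2,L]$ shows that $\psi$ and $u$ are not both square integrable. This is the
limit point property. The same argument applies at $-\infty$ and to $H_0$.

\step{The Jitomirskaya--Last inequality} \cite{JL}. With $\psi,u$ as above,
relate $L$ to $\varepsilon>0$ by $2\varepsilon\|\psi\|_L\|u\|_L=1$. Let $\chi$ be
the solution at energy $E+i\varepsilon$ which is square integrable at $+\infty$,
normalized to have the initial data of $\psi+mu$ for some complex $m$. Green's
identity gives $\varepsilon\int_0^\infty|\chi|^2=|{\rm Im}\,m|$. Variation of
constants gives
$\|\chi-\psi-mu\|_L\leq2\varepsilon\|\psi\|_L\|u\|_L\|\chi\|_L=\|\chi\|_L$. Hence
$(\|\psi\|_L-|m|\|u\|_L)^2\leq8|m|\|\psi\|_L\|u\|_L$, and so
\begin{equation}\label{JL}
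\frac1{10}\leq|m|\,\frac{\|u\|_L}{\|\psi\|_L}\leq10 .
\end{equation}

Let ${\bf y}_\pm$ be the initial data of the solutions at energy
$E+i\varepsilon$ which are square integrable at $\pm\infty$. The complex lines
they span converge as $\varepsilon\to0$, for almost every $E$. The trace of the
Weyl matrix is
\begin{equation}\label{weyl}
{\cal W}(E+i\varepsilon)=\frac{{\bf y}_+\cdot{\bf y}_-}{\det({\bf y}_+,{\bf y}_-)},
\end{equation}
with the bilinear dot product. Its Herglotz measure is a maximal spectral measure
of $H$.

\step{Proof of Theorem 4.} Call $E<E_0$ \emph{good} if the lines of ${\bf y}_\pm$
converge to those of the initial data of real solutions $\psi_\pm$ which obey
(\ref{tail}) at $\pm\infty$ respectively. Since $\Gamma_E\geq\Gamma_{E_0}$,
Theorem 2 applies at both ends for each $E<E_0$. By (\ref{sub}) and (\ref{JL}),
if the line of ${\bf y}_\pm$ converges, its limit is given by the solution of
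Theorem 2. By Fubini's theorem, almost surely almost every $E<E_0$ is good.

To pass from Lebesgue measure to the spectral measure we use Kotani's averaging
argument \cite{KS,CH}, in the following form. If $\tilde H$ is self-adjoint,
$W\geq0$ is bounded and ${\cal N}$ is a Lebesgue null set, then for almost every
$\omega\in\RR$ the spectral projection of $\tilde H+\omega W$ on ${\cal N}$
annihilates the range of $W$.

Take $\omega=B(1)$ and $W=\sigma1_{[0,1]}$. Then $H=\tilde H+\omega W$, where
$\tilde H$ depends only on the bridge $B(x)-xB(1)$ on $[0,1]$ and on the noise
outside $[0,1]$. Thus $\tilde H$ is independent of the Gaussian variable
$\omega$. The set of good energies does not depend on $\omega$, since at
$+\infty$ the condition can equally be stated for the data at $x=1$. Also, the
range of $W$ is cyclic for $H$ by the eigenfunction expansion, because no non-zero
solution vanishes on an interval. Hence, almost surely, spectrally almost every
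$E<E_0$ is good.

If $E$ is good and $\psi_\pm$ are linearly independent, then ${\cal W}(E+i0)$ is
finite and real by (\ref{weyl}). Such energies carry no spectral measure. So for
spectrally almost every $E<E_0$ we may take $\psi_+=\psi_-=\psi$. At these
energies $|{\cal W}(E+i\varepsilon)|\to\infty$, which can happen only on a
Lebesgue null set. This proves the first assertion.

Define $x_j$ by $\int_0^{x_j}\sigma^{-2}=2^j$. By the Cauchy--Schwarz inequality
and (\ref{tail}),
\begin{equation}\label{L2}
\int_{x_j}^{x_{j+1}}\psi^2\leq C\,2^{j/2}e^{-2(1-\eta)\Gamma_E(x_j)} .
\end{equation}
Under (\ref{crit}) this is summable for small $\eta$, and likewise at $-\infty$.
So spectrally almost every $E<E_0$ is an eigenvalue with eigenfunction $\psi$.
This includes every eigenvalue below $E_0$, since eigenvalues are simple and are
atoms of the spectral measure. \done

\step{Proof of Theorem 3.} We apply Theorem 4 for countably many $E_0$.

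(a) Fix $q>1$ and let $J=[x,qx]$. Sturm's comparison theorem gives
$n_E(J)\leq1+|J|(Fqx+C)^{1/2}/\pi$. As $x\to\infty$, the contribution of $J$ to
(\ref{Gamma}) is therefore at least $(1-o(1))\,\sigma^2(q-1)/(8Fq)$. We partition
at the powers of $q$, do the same on the left, and let $q\to1$. This gives
\begin{equation}\label{stark}
\liminf_{|x|\to\infty}\frac{\Gamma_E(x)}{\log|x|}\geq\frac{\sigma^2}{8F}
\end{equation}
for all $E$. If $F<\sigma^2/2$, then (\ref{crit}) holds.

If $F\geq\sigma^2/2$, put $d=1-\sigma^2/2F$, and let $E$ and $\psi$ be as in the
proof of Theorem 4. By (\ref{L2}) and (\ref{stark}),
$\|\psi\|_L^2\leq CL^{(d+\eta)/2}$ for every $\eta>0$. By (\ref{nH}) and
(\ref{prod}), $1/\varepsilon=2\|\psi\|_L\|u\|_L\geq L^{1/2}/C$. So (\ref{JL})
gives
\[
|m|\leq20\,\varepsilon\|\psi\|_L^2\leq C\varepsilon^{1-d-\eta} .
\]
The same holds on the left, and for small $\eta$ (\ref{weyl}) yields
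$|{\cal W}(E+i\varepsilon)|\geq\varepsilon^{-(1-d-\eta)}/C$. For a Herglotz
function and $0<d'<1$, the set on which
$\limsup\varepsilon^{1-d'}|{\cal W}(E+i\varepsilon)|=\infty$ has zero
$d'$-dimensional Hausdorff measure \cite{DJLS}. Letting $d'$ decrease to $d$
proves the claim.

(b) By (\ref{Lyap}), $k(E)$ is finite. The partition with a single interval gives
$\liminf\Gamma_E(x)/|x|\geq\sigma^2/(8k(E)^2+C_0\sigma^{4/3})$. So (\ref{crit})
holds, and the decay rate follows from (\ref{tail}) and H\"older's inequality.

(c) For $E>0$ we have $n_E(J)\leq1+|J|\sqrt E/\pi$. So $J=[x,qx]$ contributes at
least $(1-o(1))\,\sigma(qx)^2|J|/8E$ to (\ref{Gamma}). If $\beta<1/2$, this grows
as a power of $x$. If $\beta=1/2$, we get
$\liminf\Gamma_E(x)/\log|x|\geq\sigma_0^2/8E$ as in (a), while the denominator in
(\ref{crit}) is asymptotic to $2\log|x|$. So (\ref{crit}) holds for
$E_0<\sigma_0^2/4$. \done

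Finally we determine which extended states survive. Let $\Sigma_\pm$ be essential
supports of the absolutely continuous spectra of the Dirichlet restrictions of
$H_0$ to the two half-lines. Let ${\cal L}_\pm$ be the set of $E$ for which
$\sigma^2\varphi^4$ is integrable near $\pm\infty$ for every solution of
$H_0\varphi=E\varphi$.

\stmt{Theorem 5.} {\it Almost surely,
$(\Sigma_+\cap{\cal L}_+)\cup(\Sigma_-\cap{\cal L}_-)$ is an essential support of
the absolutely continuous spectrum of $H$.}
\medskip

That a fourth-power condition on the solutions preserves absolutely continuous
spectrum was shown for Jacobi matrices by Breuer and Last \cite{BL}. The new part
is that the condition is also necessary.

\step{Proof.} An essential support for $H$ is the union of those for its two
half-line restrictions, so we treat the right half-line. There it is the set of
$E$ at which the line of ${\bf y}_+$ has a non-real limit. By (\ref{JL}), up to a
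null set, this is the set on which all non-zero real solutions have comparable
norms $\|\cdot\|_L$ as $L\to\infty$. The same holds for $H_0$.

If $E\notin{\cal L}_+$, Theorem 2 shows that almost surely the norms are not
comparable. If $E\in{\cal L}_+$, the martingale (\ref{mart}) converges. The
solution with initial data $w$ then differs by $o(|v(x)|)$ from the noiseless
solution with initial data $S_\infty w$. Since $H_0$ is limit point,
$\|v\|_L\to\infty$, so their norms differ by $o(\|v\|_L)$. Hence the norms are
comparable for $H$ exactly when they are for $H_0$. Fubini's theorem completes
the proof. \done

\section{Discussion}

We have shown that white noise localizes a particle in one dimension in every
background which lies above $-F|x|-C$ for some $F<\sigma^2/2$. A background may
resonate with the particle or contain barriers of any height. It cannot reduce
the growth between two of its nodes, to leading order, below that of a free
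particle with the same node spacing. For a periodic background, (\ref{mu}) turns
the positivity of the Lyapunov exponent used in \cite{BC} into a quantitative
bound, valid up to the band edges and independent of the shape of the potential.
In the language of reheating, it bounds from below the growth rate of every mode
under homogeneous white noise.

The theorems require the noise to have an independent white component, however
weak. Continuous noise of the kind considered in \cite{BC} may be present in
addition, but is not covered on its own. Some roughness of the noise is necessary
for Theorem 3(a), since a bounded and sufficiently smooth potential leaves the
spectrum absolutely continuous in every non-zero constant field \cite{Ben}.

We have not computed $C_0$, and we have not addressed dynamical localization or
the conjecture of \cite{BC} on the instability bands. We also leave open whether
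the constant background minimizes the Lyapunov exponent exactly, at a given
integrated density of states of $H$, and not only to leading order.

\end{document}
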